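\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\bv}{\mathbf v}
\newcommand{\bD}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rv}{R^{\mathbf v}_{\bar\rho}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rM}{\mathrm M}
\DeclareMathOperator{\Spec}{Spec}
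\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}

\title[Connectedness of crystalline deformation rings]{Connectedness of crystalline deformation rings beyond the Fontaine--Laffaille range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be odd. We show that the crystalline deformation ring of an absolutely irreducible $3$-dimensional mod $p$ representation of $G_{\Q_p}$ is zero or a domain for all $p$-restricted Hodge--Tate weights, and that this fails in every dimension $n\geq4$. In any dimension and over any unramified base, we prove the same conclusion for all semisimple residual representations under an explicit congruence condition on the weights. The condition allows weights of size about $p^2/n$.
\end{abstract}

\maketitle
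\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper studies the components of crystalline deformation rings whose Hodge--Tate weights may spread beyond $p$. Let $p$ be an odd prime, $K/\Q_p$ a finite unramified extension and $\bar\rho:G_K\to\GL_n(\F)$ a representation over a finite field of characteristic $p$. A Hodge--Tate type $\bv$ assigns to each embedding $\tau$ of $K$ a set $\bv_\tau$ of $n$ distinct integers. Let $\Rv$ be the reduced, $p$-torsion free, framed crystalline deformation ring of type $\bv$. By \cite[Thm.~3.3.8]{Kis}, $\Rv[\frac1p]$ is regular and equidimensional of dimension $n^2+d$, where $d=[K:\Q_p]\binom n2$. So a nonzero $\Rv$ is a domain exactly when its generic fiber is connected. If $\bar\rho$ is absolutely irreducible, it makes no difference whether one uses the framed or the unframed ring.

Liu \cite[Thm.~1.1]{Liu} proved connectedness when $K=\Q_p$, $\bar\rho$ is irreducible of dimension $3$, and $\bv=\{0,r,s\}$ with
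\begin{equation}\label{eq-Liu}
2\leq r\leq p-2,\qquad p+2\leq s\leq r+p-2.
\end{equation}
The types that occur in the weight part of Serre's conjecture are the \emph{$p$-restricted} ones, in which consecutive weights differ by at most $p$. Our first result treats all of them.

\begin{thm}\label{thm-three}
Let $\bar\rho:G_{\Q_p}\to\GL_3(\F)$ be absolutely irreducible, and let $\bv=\{0,r,s\}$ with $1\leq r\leq p$ and $1\leq s-r\leq p$. Then $\Rv$ is zero or a domain.
\end{thm}

Three is the largest dimension in which such a statement holds.

\begin{thm}\label{thm-counter}
Let $n\geq4$ and $p\geq\max\{11,n+2\}$, and let $\bv$ be the $p$-restricted type $\{0,3,p+2,p+5\}\cup\{a\in\Z:6\leq a\leq n+1\}$. There is an absolutely irreducible $\bar\rho:G_{\Q_p}\to\GL_n(\F)$ for which $\Spec\Rv[\frac1p]$ has at least two connected components.
\end{thm}

On the other hand, \eqref{eq-Liu} is a case of a condition that suffices in every dimension. Put $h=\max_\tau(\max\bv_\tau-\min\bv_\tau)$. We call $\bv$ \emph{generic} if
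\begin{equation}\label{eq-generic}
\mu-\mu'\not\equiv k\pmod p\quad\text{for all $\tau$, all $\mu\neq\mu'$ in $\bv_\tau$ and all integers $|k|\leq\tfrac h{p-1}$.}
\end{equation}

\begin{thm}\label{thm-generic}
Let $K/\Q_p$ be unramified, $\bar\rho:G_K\to\GL_n(\F)$ semisimple and $\bv$ generic. Then $\Rv$ is zero or a domain.
\end{thm}

For a $p$-restricted type $\{0,r,s\}$ with $s>p$, condition \eqref{eq-generic} is equivalent to \eqref{eq-Liu}. Generic types need not be $p$-restricted, and $h$ can have size about $p^2/n$. The inequality in \eqref{eq-generic} cannot be made strict (Remark \ref{rmk-sharp}).

Weights in an interval of length at most $p$ are the subject of \cite{FL} and \cite{Bar}. Le, Le Hung, Levin and Morra \cite{LLHLM} prove an analogue of Theorem \ref{thm-generic} for potentially crystalline rings whose tame inertial type is sufficiently generic. That hypothesis excludes the crystalline case. Bhatt, Gee and Kisin \cite{BGK} constrain $\bar\rho$ for arbitrary $\bv$. Chen and Nie \cite{CN} found disconnected Kisin varieties for irreducible $\bar\rho$; those varieties involve no crystalline condition.

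Our method is as follows. As in \cite{Kis}, we pass to a moduli space of lattices, here Wach modules. In the situation of Theorems \ref{thm-three} and \ref{thm-generic} it is the spectrum of a local ring $R$. We filter $R$ so that $p$ has a symbol $t$, and embed $\Spec\gr R$ in an explicit scheme over $\F[t]$. Up to an affine space, this scheme is a flag variety for $t\neq0$ and lies in an affine Springer fiber for $t=0$. A dimension count then leaves room for only one component of $R$. The main calculation is Lemma \ref{lem-symbol}. The type $\{0,p,2p\}$ needs a separate argument.

Several ideas come from earlier work. The graded ring plays the role of the contracting torus action in \cite{LLHLM}. The first equation of our model is a form of the $\mu_p$-equivariance of \cite{BGK}, and the degeneration to monomial lattices follows \cite{CN} and \cite{BGK}. Eigenvalue conditions are used to isolate a Hodge type in \cite{BLHL}. The lifts needed for Theorem \ref{thm-counter} are computed by the descent method of \cite{BL}, \cite{BLL} and \cite{Liu}.

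\subsection{Notations}
The coefficient field is $F\supset K$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge it freely. The cyclotomic character has weight $1$. After a twist we assume $\min\bv_\tau=0$ for all $\tau$. For an $\cO$-algebra $A$ put $\fS_A=(\cO_K\otimes_{\Z_p}A)[\![u]\!]=\prod_\tau A[\![u]\!]$, and let $\fS=\fS_\cO$. A subscript $\tau$ denotes the $\tau$-component of a module. We write $E=u+p$ and $[a]=(1-(1-p)^a)/p$, so that
\begin{equation}\label{eq-bracket}
[a]\equiv a\pmod p,\qquad[a+pl]\equiv[a]+pl\pmod{p^2}.
\end{equation}
We call the hypotheses of Theorem \ref{thm-generic} \emph{Case G}, and those of Theorem \ref{thm-three} \emph{Case T}. In both cases $h<p^2$, and in Case G even $h/(p-1)<p$.

\section{Classification of residual Wach modules}

\subsection{Wach modules and their moduli}
Let $\varphi$ and $a\in\Z_p^\times$ act on $\Z_p[\![q-1]\!]$ by $q\mapsto q^p$ and $q\mapsto q^a$. The invariants of the torsion subgroup $\Delta\subset\Z_p^\times$ form the ring $\Z_p[\![u]\!]$, where $u+p=E=1+\sum_{a\in\Delta}q^a$. Up to units, $u$ is $(q-1)^{p-1}$ and $E$ is $(q^p-1)/(q-1)$. Let $\gamma$ be the generator $1-p$ of $\Gamma=1+p\Z_p$, and put
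\[\partial=u^{-1}(\gamma-1),\qquad\text{so that}\quad\partial(fm)=\partial(f)m+\gamma(f)\partial(m).\]
Since $\gamma$ fixes the point $E=0$ with derivative $1-p$, we have
\begin{equation}\label{eq-basic}
\varphi(u)\in uE^{p-1}(1+p\Z_p[\![u]\!]),\qquad\partial(E^a)\equiv[a]E^a\pmod{E^{a+1}}.
\end{equation}

Let $\bD(\rho)$ be the $\Delta$-invariant part of the covariant \'etale $(\varphi,\Z_p^\times)$-module of a representation $\rho$ over $A$. A \emph{Wach lattice} is a projective $\fS_A$-lattice $N\subset\bD(\rho)$ with
\[E^h\varphi^*N\subset N\subset\varphi^*N,\qquad\partial N\subset N.\]
We use the following results of \cite[\S\S II--III]{Ber}; see also \cite[\S2]{KR}. If $\rho:G_K\to\GL_n(\cO)$ is crystalline of type $\bv$, then $\bD(\rho)$ has a unique Wach lattice $N=N(\rho)$. Over the ring $\cA$ of analytic functions on the disc $|u|\leq|p|$ there are identifications, compatible with $\varphi$,
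\begin{equation}\label{eq-Berger}
\cA\otimes\varphi^*N=\cA\otimes D_{\rm cris}(\rho),\qquad\cA\otimes N=\sum_aE^a\cA\otimes\Fil^{-a}D_{\rm cris}(\rho).
\end{equation}
So after inverting $p$ the elementary divisors of $N_\tau\subset(\varphi^*N)_\tau$ are the $E^\mu$ with $\mu\in\bv_\tau$. By \eqref{eq-basic}, $\partial$ acts on $E^a\varphi^*N/E^{a+1}\varphi^*N$ as $[a]$. Hence
\begin{equation}\label{eq-Sen}
\det(T-\partial\mid N_\tau/EN_\tau)=\prod_{\mu\in\bv_\tau}(T-[\mu]).
\end{equation}

Wach lattices in the universal lift are parametrized by a projective $\Rv$-scheme, by the construction of \cite[Prop.~1.3, Cor.~1.5.1]{Kis}. Indeed, over an Artinian quotient of $\Rv$ the element $E$ divides a power of $u$, and $\varphi(u^M)=u^{pM}$ for $M$ a large power of $p$. So the height condition bounds the lattices uniformly, as in that reference. Stability under $\partial$ is a closed condition, and the resulting projective formal scheme algebraizes. Let $\cL$ be the reduced closure of the generic fiber of this scheme.

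\begin{lemma}\label{lem-L}
We have $\cL[\frac1p]=\Spec\Rv[\frac1p]$. Every closed point of $\cL$ is the reduction of $N(\rho)$ for a lift $\rho$ of type $\bv$.
\end{lemma}
\begin{proof}
The map $\cL[\frac1p]\to\Spec\Rv[\frac1p]$ is proper and bijective on $\overline\Q_p$-points. So it is finite and birational, and its target is normal. The second claim holds because $\cL$ is $\cO$-flat.
\end{proof}

\subsection{Monomial bases}\label{subsec-monomial}
Let $\bar\rho$ be semisimple, hence a sum of representations induced from characters of unramified extensions. Then $\bD(\bar\rho)$ has an $\F(\!(u)\!)$-basis $(\bar e_j)$, indexed by a set $J=\bigsqcup_\tau J_\tau$ with a permutation $j\mapsto j^+$, such that
\begin{equation}\label{eq-monomial}
\varphi(\bar e_j)\in\F^\times u^{-\lambda_j}\bar e_{j^+},\qquad\gamma(\bar e_j)=(\gamma(u)/u)^{x_j}\bar e_j,\qquad x_{j^+}=px_j+\lambda_j.
\end{equation}
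Here $\lambda_j\in\Z$, and the last equation determines $x_j\in\Z_{(p)}$. The classes modulo $\Z$ of the $x_j$, $j\in J_\tau$, encode the characters of $\bar\rho$ on inertia. They are distinct if $\bar\rho$ is absolutely irreducible. We fix one such basis and call the bases $(u^{k_j}\bar e_j)$ \emph{monomial}. They satisfy \eqref{eq-monomial} with
\begin{equation}\label{eq-shift}
x'_j=x_j+k_j,\qquad\lambda'_j=\lambda_j+k_{j^+}-pk_j.
\end{equation}
Put $J^\tau=\{j:j^+\in J_\tau\}$; this is $J_{\tau'}$ for a Frobenius twist $\tau'$ of $\tau$. A monomial basis is \emph{admissible} if $0\leq\lambda_j\leq h$ for all $j$, and $(\lambda_j)_{j\in J^\tau}$ has the same sum and the same multiset of residues modulo $p$ as $\bv_\tau$, for all $\tau$. In that case
\begin{equation}\label{eq-xbound}
-h/(p-1)\leq x_j\leq0.
\end{equation}

Given a monomial basis with $\F[\![u]\!]$-span $N_0$, put
\[\fg=\bigoplus_\tau\End_{\F(\!(u)\!)}\bD(\bar\rho)_\tau\ \supset\ \fk=\bigoplus_\tau\End_{\F[\![u]\!]}N_{0,\tau}.\]
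For $i,j\in J_\tau$ let $\eps_{ij}$ be the matrix unit sending $\bar e_j$ to $\bar e_i$. We give $u^k\bar e_j$ the degree $k+x_j$, and the \emph{monomial} $\beta=u^k\eps_{ij}$ the degree $k+x_i-x_j$. The degree of a sum is the least degree of its terms. The operators $\varphi$ and $\partial$ act on $\fg$, and
\begin{equation}\label{eq-degree}
\varphi(\beta)\in\F^\times u^{pk+\lambda_j-\lambda_i}\eps_{i^+j^+},\quad\deg\varphi(\beta)=p\deg\beta,\quad\partial\beta\in(\deg\beta+u\F[\![u]\!])\beta.
\end{equation}
A monomial is \emph{resonant} if its degree lies in $p\Z_{(p)}$. It is \emph{exceptional} if it is resonant, lies in $\fk$ and has negative degree. We consider the condition
\begin{equation}\label{eq-R}
\text{every resonant monomial $u^k\eps_{ij}$ with $k<0$ has negative degree.}
\end{equation}
Equivalently, every resonant monomial with $k>0$ has positive degree.

\begin{lemma}\label{lem-gr}
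In Cases G and T, let $\bar N$ be the reduction of $N(\rho)$ for a lift $\rho$ of type $\bv$. There is an admissible basis such that $\bar N=(1+Z)N_0$ with $Z\in\fg$ of positive degree. If this basis satisfies \eqref{eq-R}, then $\bar N=N_0$.
\end{lemma}
\begin{proof}
The lowest degree parts of the elements of $\bar N$ span a graded free $\F[u]$-module $\gr\bar N$. Let $d_j$, $j\in J$, be the degrees of a homogeneous basis. We have $\gr\varphi^*\bar N=\varphi^*\gr\bar N$, and the cokernel of $\gr\bar N\subset\varphi^*\gr\bar N$ is killed by $u^h$. By graded elementary divisors, $d_{\sigma(j)}-pd_j\in[0,h]$ for a permutation $\sigma$ of $J$. So the $d_j$ lie in the interval \eqref{eq-xbound}.

As $\partial$ acts by $m$ in degree $m$, equation \eqref{eq-Sen} shows that $(d_j)_{j\in J_\tau}$ is congruent to $\bv_\tau$ modulo $p$. In Case G these $d_j$ are therefore distinct modulo $\Z$, by \eqref{eq-generic}. In Case T this holds by irreducibility. So $\gr\bar N$ is spanned by a monomial basis. This basis is admissible, since passing to $\gr$ preserves colengths. The first claim follows.

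Suppose $\bar N\neq N_0$. Multiplying $1+Z$ on the right by elements $1+Z'$, with $Z'\in\fk$ of positive degree, we may assume that no monomial in the lowest degree part of $Z$ lies in $\fk$. Stability of $\bar N$ under $\partial$ gives $(1+Z)^{-1}\partial Z\in\fk$. By \eqref{eq-degree} those monomials are resonant, contrary to \eqref{eq-R}.
\end{proof}

\subsection{Uniqueness}
\begin{lemma}\label{lem-list}
Let $1\leq r,s-r\leq p$. A triple of integers in $[0,s]$ with the same sum and residues modulo $p$ as $(0,r,s)$ is a permutation of $(0,r,s)$ or of $(p,r,s-p)$.
\end{lemma}
\begin{proof}
Write it as $(pa,r+pb,s-p(a+b))$; then $|b|\leq1$. If $b=0$, then $a\in\{0,1\}$, or $a=2$ and $s=2p$. If $b=1$, then $s=r+p$ and the triple is $(pa,s,r-pa)$, with $a=0$, or $a=1$ and $r=p$. The case $b=-1$ follows by the symmetry $\mu\mapsto s-\mu$.
\end{proof}

In Case T we take $J=\Z/3$ and $j^+=j+1$. With $\varkappa=p^2+p+1$, equation \eqref{eq-monomial} gives
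\begin{equation}\label{eq-delta}
\varkappa(x_{j+1}-x_j)=p(\lambda_j-\lambda_{j+1})+(\lambda_j-\lambda_{j-1}).
\end{equation}
So $|x_i-x_j|<2$ for an admissible basis. Replacing $\rho$ by $\rho^\vee(s)$ replaces $r$ by $s-r$ and $\lambda_j$ by $s-\lambda_j$. We call this \emph{duality}.

\begin{thm}\label{thm-classification}
In Cases G and T, suppose $\Rv\neq0$. There is exactly one admissible basis, and it satisfies \eqref{eq-R}. Its span $N_0$ is the reduction of $N(\rho)$ for every lift $\rho$ of type $\bv$. In Case G there is no exceptional monomial.
\end{thm}
\begin{proof}
By Lemma \ref{lem-gr}, only uniqueness, \eqref{eq-R} and the last sentence need proof.

In Case G, two admissible bases differ by integers $k_j$ with $|k_j|\leq h/(p-1)<p$. Each $k_j$ is congruent to a difference of elements of some $\bv_\tau$, so $k_j=0$ by \eqref{eq-generic}. A monomial $u^k\eps_{ij}$ that violates \eqref{eq-R} or is exceptional has $i\neq j$, $|k|\leq|x_i-x_j|\leq h/(p-1)$ and $k\equiv x_j-x_i$. This again contradicts \eqref{eq-generic}.

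In Case T, if the $\lambda_j$ differ by at most $p$, then all $|x_i-x_j|<1$ and \eqref{eq-R} is clear. Otherwise Lemma \ref{lem-list} gives $\lambda=(0,r,s)$ up to rotation and duality. The numbers $\varkappa|x_{j+1}-x_j|$ are then
\[pr+s,\qquad p(s-r)-r,\qquad ps+(s-r).\]
Since $|x_i-x_j|$ is less than $2$ and is not $1$, a failure of \eqref{eq-R} requires one of them to be congruent to $1$ modulo $p$ and at least $\varkappa+p=(p+1)^2$. The first two are too small. For the third, the congruence forces $s-r=1$, and then it is at most $\varkappa$.

Suppose two admissible bases differ by $k\neq0$. Then $\sum k_j=0$, so some $k_i-k_j\geq2$ and one of the bases has some $|x_i-x_j|\geq1$. We may assume that it has $\lambda=(0,r,s)$. The other has
\[\lambda'=(k_2-pk_1,\ r+k_3-pk_2,\ s+k_1-pk_3).\]
All $|k_i-k_j|\leq3$, and $\lambda'_1\geq0$, $\lambda'_3\leq s$. This leaves
\[k=(-1,1,0),\quad(-1,0,1),\quad(-1,-1,2),\quad(-2,1,1).\]
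The last two give an entry of $\lambda'$ larger than $s$. The first two give $(p+1,r-p,s-1)$ and $(p,r+1,s-p-1)$. In both cases Lemma \ref{lem-list} forces $r=p$ and $s=p+1$. Then $x_2-x_1=-1$, contrary to irreducibility.
\end{proof}

\section{A criterion for connectedness}
In this section and in \S\S\ref{subsec-none}--\ref{subsec-Steinberg} we are in Case G or T, and $\Rv\neq0$. By Lemma \ref{lem-L} and Theorem \ref{thm-classification}, $\cL=\Spec R$ for a finite local $\Rv$-algebra $(R,\fm)$ with residue field $\F$. The ring $R$ is reduced, $\cO$-flat and equidimensional of dimension $1+n^2+d$, and $R[\frac1p]=\Rv[\frac1p]$. It carries a Wach lattice $N\subset V:=\varphi^*N$ satisfying \eqref{eq-Sen}.

A \emph{basis} of $N$ will mean a basis $(e_j)$, with $e_j\in N_\tau$ for $j\in J_\tau$, that lifts the admissible basis. We write
\[\partial e_j=\sum_{i,\ k\geq0}g_{ijk}E^ke_i,\qquad g_\beta:=g_{ijk}\in R\quad\text{for }\beta=u^k\eps_{ij}.\]
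Then $g_{ijk}\in\fm$ for $i\neq j$, and $g_{jj0}\equiv x_j$. Let $\Theta=(g_{ij0})$ be the matrix of $\partial$ on $N/EN$.

\subsection{The model}
Fix $\tau$. For an $\F[t]$-algebra $B$ let $W=\bigoplus_{j\in J^\tau}B[z]\phi_j$. Define $B$-linear operators on $W$ by
\[\nabla_0(z^a\phi_j)=az^a\phi_j,\qquad\nabla_1(z^a\phi_j)=\bigl(lt+(l+x_j)z^p\bigr)z^a\phi_j,\quad l=\lfloor a/p\rfloor.\]
Let $\cM_\tau(B)$ be the set of $B[z]$-modules $L$ with $z^hW\subset L\subset W$ such that $W/L$ is locally free over $B$ of rank $\sum_{\mu\in\bv_\tau}\mu$, both $L$ and $zL$ are stable under $\nabla_0$ and $\nabla_1$, and
\begin{equation}\label{eq-charpoly}
\det(T-U\nabla_0-\nabla_1\mid L/zL)=\prod_{\mu\in\bv_\tau}(T-U\mu-\lfloor\mu/p\rfloor t)\quad\text{in }B[T,U].
\end{equation}
This defines a closed subscheme of a Grassmannian over $\F[t]$.

\begin{prop}\label{prop-model}
\begin{enumerate}
\item Over $\F[t^{\pm1}]$, the scheme $\cM_\tau$ is isomorphic to the variety of full flags in rank $n$.
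\item Its fiber at $t=0$ has dimension at most $\binom n2$, unless we are in Case T with $\bv=\{0,p,2p\}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The matrix $g=\diag((1+z^p/t)^{-x_j})$ acts on the $z$-adic completion of $W$. It commutes with $\nabla_0$, and $g^{-1}\nabla_1g$ multiplies $z^a\phi_j$ by $(t+z^p)\lfloor a/p\rfloor$. Now $t+z^p$ is a unit, and the pairs $(a,\lfloor a/p\rfloor)\in\F_p^2$ are distinct for $0\leq a\leq h$. So the stability conditions say that $g^{-1}L$ is graded by powers of $z$, that is, given by an increasing filtration of $B^n$ by subbundles. Condition \eqref{eq-charpoly} says that its jumps are $\bv_\tau$.

(2) We count parameters in Schubert cells, as is usual for affine Springer fibers \cite{GKM}. Number $J^\tau$ as $1,\dots,n$ and order the $z^a\phi_j$ lexicographically by $(a,j)$. Let $L$ be a point over a field $B$ with $t=0$. The smallest terms of its elements span a module $\bigoplus z^{\ell_j}B[z]\phi_j$ with $0\leq\ell_j\leq h$. There is a unique $b_j\in L$ that equals $z^{\ell_j}\phi_j$ plus larger terms $z^a\phi_i$ with $a<\ell_i$. Stability under $\nabla_0$ gives
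\[b_j=z^{\ell_j}\Bigl(\phi_j+\sum_{i,k}c_{ijk}z^{pk}\phi_i\Bigr),\qquad pk<\ell_i-\ell_j,\quad nk+i-j>0.\]
Stability under $\nabla_1$ then gives
\[\sum_{i,k}(k+x_i-x_j)c_{ijk}z^{\ell_j+p(k+1)}\phi_i\in L.\]
Use the $b_i$ to remove all terms $z^a\phi_i$ with $a\geq\ell_i$. For $p(k+1)<\ell_i-\ell_j$ we obtain an expression for $(k+x_i-x_j)c_{ijk}$ as a sum of products of at least two of the $c$'s. It is homogeneous if $c_{ijk}$ has degree $nk+i-j$. So $c_{ijk}$ is determined by coordinates of smaller degree, unless
\[\text{(a) }\ell_i-\ell_j\leq p(k+1),\qquad\text{or}\qquad\text{(b) }p(k+1)<\ell_i-\ell_j\text{ and }k+x_i-x_j\equiv0.\]
Each unordered pair $\{i,j\}$ contributes at most one coordinate of kind (a). In Case G there is none of kind (b), by \eqref{eq-generic}.

In Case T, kind (b) requires $k=0$ and $x_i\equiv x_j$. The $x_j$ are not all congruent, so we may number a congruent pair as $1,2$. The only possible coordinate of kind (b) is then $c_{210}$, with $\ell_2-\ell_1>p$. Lemma \ref{lem-list} applies to $\ell$ by \eqref{eq-charpoly}, and gives $\ell=(0,s,r)$. Since $s-r\leq p$, the pair $\{2,3\}$ now contributes nothing, and the total is again at most $3$.
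\end{proof}

\subsection{Tangent vectors}
Fix a basis of $N$. A tangent vector $\xi:R/\varpi\to\F[\epsilon]$ gives a Wach lattice, which the basis identifies with $N_0[\epsilon]$. Its operators have the form $(1+\epsilon Y)\varphi$ and $(1+\epsilon uX)\gamma$, where $Y=Y_\xi\in\fg$ and $X\in\fk$. They commute, so
\begin{equation}\label{eq-cocycle}
\partial Y=u^{p-1}\varphi(X)-X.
\end{equation}

\begin{lemma}\label{lem-tangent}
Consider the tangent vectors $\xi$ such that $Y_\xi\in\fk$, no exceptional monomial occurs in $Y_\xi$, and $\xi(g_\beta)=0$ for all $\beta\in\fk$ of negative degree. They form a space of dimension at most $n^2$.
\end{lemma}
\begin{proof}
The last condition says $\deg X\geq0$, so $\deg\partial Y\geq0$. If the lowest monomial in some entry of $Y$ had negative degree, it would be exceptional by \eqref{eq-degree}. So $\deg Y\geq0$, and $Y=Y_0+(\varphi-1)Z$ with $Y_0$ in the degree zero part $\fg_0$ and $\deg Z>0$.

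Since $\gamma$ fixes $\fg_0$, equation \eqref{eq-cocycle} shows that $\varphi$ fixes $(\gamma-1)Z-uX$. This element has positive degree, so it vanishes. Thus $\partial Z=X\in\fk$, and \eqref{eq-R} gives $Z\in\fk$. The automorphism $1+\epsilon Z$ of $N_0[\epsilon]$ turns $(Y,X)$ into $(Y_0,0)$.

The linear map $\xi\mapsto Y_0\in\fg_0/(\varphi-1)\fg_0$ has a target of dimension $h^0:=\dim\fg_0^{\varphi=1}=\dim\End_{G_K}\bar\rho$. We have $\fg_0\subset\fk$ by \eqref{eq-R}. So for $\xi$ in the kernel, the Wach lattice is isomorphic to the constant one, and the lift $\rho_\xi$ is a coboundary. Moreover $\rho_\xi$ determines $\xi$, because the automorphisms $1+\epsilon\fg_0^{\varphi=1}$ preserve $N_0[\epsilon]$. So the kernel has dimension at most $n^2-h^0$.
\end{proof}

\subsection{Symbols}
Choose finitely many generators of $\fm$, including $\varpi$, and give them positive rational weights, with weight $p\,v_p(\varpi)$ for $\varpi$. Let $\Fil^aR$ be the ideal generated by the products of generators of total weight at least $a$. Write $\wt$ for the associated order function. The ring $\gr R$ is generated over $\F$ by the \emph{symbols} of the generators, that is, their classes in the assigned weights. Let $t\in\gr^pR$ be the class of $p$.

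Filter $V$ by giving $rE^a\varphi(e_j)$ the weight $\wt(r)+a-\lambda_j$, and a sum the least weight of its terms. Then $\gr V=\bigoplus_j(\gr R)[z]\phi_j$, where $z$ and $\phi_j$ are the symbols of $E$ and $\varphi(e_j)$. By \eqref{eq-basic}, $\varphi(u)$ and $\varphi(E)$ have the symbols $z^p$ and $z^p+t$. Put
\[\Psi(T)=-\prod_{k=0}^{p-1}(T-[k]).\]
By \eqref{eq-bracket} and Wilson's theorem,
\begin{equation}\label{eq-Psi}
\Psi([a])\equiv p\lfloor a/p\rfloor\pmod{p^2}.
\end{equation}

\begin{lemma}\label{lem-symbol}
Assume $\wt(g_{ijk})>\lambda_i-\lambda_j-pk$ for all $i\neq j$ and $k\geq0$. Then $\partial$ preserves the filtration of $V$ and induces $\nabla_0$ on $\gr V$. The operator $\Psi(\partial)$ raises weights by at least $p$, and induces $\nabla_1+z^p\sigma(\nabla_0)$ for a polynomial $\sigma\in\F_p[T]$.
\end{lemma}
\begin{proof}
Give $N$ the auxiliary weights $\wt'(rE^ke_j)=\wt(r)+pk-\lambda_j$. Then $\wt\varphi(m)\geq\wt'(m)$. By the hypothesis and \eqref{eq-basic}, $\partial$ does not lower $\wt'$, and modulo higher weight
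\begin{equation}\label{eq-aux}
\partial(u^le_j)\equiv(lEu^{l-1}+x_ju^l)e_j.
\end{equation}
For $f\in R[\![E]\!]$ and $m\in N$ we have
\begin{equation}\label{eq-Leibniz}
\partial(f\varphi(m))=\partial(f)\varphi(m)+\gamma(f)\tfrac{\varphi(u)}u\varphi(\partial m).
\end{equation}
Since $E^{p-1}$ divides $\varphi(u)/u$, the claim about $\partial$ follows.

Let $0\leq k<p$. On $E^k\Z_p[\![E]\!]/(E^{k+p})$ the operator $\partial$ is triangular, with diagonal entries distinct modulo $p$. So there are $f_k\in E^k(1+E\Z_p[\![E]\!])$ and $\sigma_k\in\Z_p$ with
\[(\partial-[k])f_k\equiv\sigma_kE^{k+p}\pmod{E^{k+p+1}}.\]
Put $\tilde f_k=\gamma(f_k)\varphi(u)/u$, a multiple of $E^{k+p-1}$. As $[k+p-1]\equiv[k]-1$ modulo $p$, there is $\kappa_k\in\Z_p$ with
\[(\partial-[k]+1)\tilde f_k\equiv\kappa_kE^{k+p}\pmod{(pE^{k+p-1},E^{k+p+1})}.\]
For $m=u^le_j$ consider $\zeta=f_k\varphi(m)+\tilde f_k\varphi(\partial m)$. It has weight $w=k+pl-\lambda_j$ and symbol $z^{k+pl}\phi_j$. By \eqref{eq-Leibniz},
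\begin{multline*}
(\partial-[k])\zeta=\bigl((\partial-[k])f_k\bigr)\varphi(m)+\bigl((\partial-[k]+1)\tilde f_k\bigr)\varphi(\partial m)\\+\gamma(\tilde f_k)\tfrac{\varphi(u)}u\varphi(\partial^2m).
\end{multline*}
The last term has weight at least $w+2p-2>w+p$. So $(\partial-[k])\zeta$ has weight at least $w+p$, and by \eqref{eq-aux} its class in that weight is
\begin{equation}\label{eq-class}
(\sigma_kz^p+\kappa_k\nabla_1)(z^{k+pl}\phi_j).
\end{equation}
Here $\nabla_0$ acts by $k$, and $-\prod_{i\neq k}(k-i)=1$ in $\F_p$. So \eqref{eq-class} is also the class of $\Psi(\partial)\zeta$. The symbols of the elements $\zeta$ form a basis of $\gr V$ over $\gr R$, and the weights are discrete. Hence $\Psi(\partial)$ raises all weights by at least $p$, and the induced map is given by \eqref{eq-class}.

It remains to see that $\kappa_k\equiv1$ modulo $p$. This constant does not depend on $N$. Apply \eqref{eq-class} with $l=1$ to the trivial Wach module over $\Z_p$, where $\wt(p)=p$. The class of $\Psi(\partial)E^{k+p}$ is $\kappa_ktz^{k+p}$ modulo $z^{k+p+1}$. By \eqref{eq-basic} and \eqref{eq-Psi} it is also $tz^{k+p}$.
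\end{proof}

\subsection{The criterion}
\begin{lemma}\label{lem-Rees}
Let $\delta=\dim R$. Suppose that $\gr R$ has at most one prime $\mathfrak P$ with $\dim(\gr R)/\mathfrak P\geq\delta$, and that $(\gr R)_{\mathfrak P}$ is a field. Then $R$ is a domain.
\end{lemma}
\begin{proof}
Scale the weights to be integers, and form the noetherian ring $\cR=\bigoplus_{a\in\Z}\Fil^aR\cdot T^{-a}\subset R[T^{\pm1}]$. Then $\cR/T=\gr R$. A prime $\fp$ of $R$ gives a prime $\fp^*=\fp R[T^{\pm1}]\cap\cR$, and $\cR/\fm^*=\F[T]$.

If $\fp$ is minimal, then $\cR/\fp^*$ has dimension at least $\delta+1$ at $(\fm^*,T)$, because $R$ is equidimensional. So $\cR/(\fp^*,T)$ has dimension at least $\delta$, and $\fp^*\subset\mathfrak P$. The maximal ideal of $\cR_{\mathfrak P}$ is generated by the nonzerodivisor $T$, so $\cR_{\mathfrak P}$ is a discrete valuation ring. Hence the reduced ring $R$ has only one minimal prime.
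\end{proof}

\begin{prop}\label{prop-criterion}
Exclude Case T with $\bv=\{0,p,2p\}$. Suppose that $N$ has a basis with the following properties.
\begin{enumerate}
\item We have $g_\beta=0$ for every monomial $\beta\in\fk$ of negative degree, except possibly for one exceptional monomial $\beta_0=\eps_{i_0j_0}$ with $\lambda_{i_0}-\lambda_{j_0}<p$.
\item If a tangent vector $\xi$ has $Y_\xi\in\fk$, then no exceptional monomial occurs in $Y_\xi$.
\end{enumerate}
Then $R$ is a domain.
\end{prop}
\begin{proof}
\emph{The filtration.} The map $N\to V$ is injective modulo $\fm$, so $V/N$ is $R$-free on the $E^c\varphi(e_i)$ with $0\leq c<\lambda_i$. Thus $N$ has a topological $R$-basis
\[b_{a,j}=E^a\varphi(e_j)+\sum_{i,\ c<\lambda_i}y_{a,j}^{c,i}E^c\varphi(e_i)\qquad(a\geq\lambda_j).\]
The $y$'s lie in $\fm$ and vanish for $a\geq h$. A tangent vector that kills them has $Y_\xi\in\fk$. So by Lemma \ref{lem-tangent}, $\fm$ is generated by $\varpi$, the $y$'s, $g_{\beta_0}$ if $\beta_0$ is present, and $n^2$ further elements. Give $y_{a,j}^{c,i}$ the positive weight $(a-\lambda_j)-(c-\lambda_i)$, give $g_{\beta_0}$ the weight $p-\frac12$, and give the further elements the weight $1$.

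We check the hypothesis of Lemma \ref{lem-symbol}. It is clear if $pk\geq\lambda_i-\lambda_j$. Otherwise $\varphi(u^k\eps_{ij})$ is resonant and lies outside $\fk$. So $u^k\eps_{ij}$ has negative degree by \eqref{eq-R}, and (1) applies.

\emph{A point of the model.} Let $L=\gr N\subset\gr V$, for the induced filtration. The symbols of the $b_{a,j}$ form a basis of $L$ over $\gr R$, and the $z^c\phi_i$ with $c<\lambda_i$ span a complement. The operators $\partial$ and $\Psi(\partial)$ preserve $N$ and $EN$. So by Lemma \ref{lem-symbol}, $\nabla_0$ and $\nabla_1$ preserve $L$ and $zL$.

The elements $b_{\lambda_j,j}$ have weight $0$ and freely generate $N$ over $R[\![E]\!]$. By the graded Nakayama lemma their symbols generate $L$ over $(\gr R)[z]$, and they do so freely because $L[\frac1z]=(\gr V)[\frac1z]$. Hence the matrix of $\Psi(\partial)$ on $N/EN$ in these generators has entries in $\Fil^pR$, and its class in weight $p$ is the matrix of $\nabla_1$ on $L/zL$. By \eqref{eq-Sen},
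\[\det(T-U\partial-\Psi(\partial)\mid N_\tau/EN_\tau)=\prod_{\mu\in\bv_\tau}(T-U[\mu]-\Psi([\mu])).\]
Give $T$ and $U$ weight $p$ and take classes in weight $np$. By \eqref{eq-Psi} we get \eqref{eq-charpoly}. So $L_\tau\in\cM_\tau(\gr R)$.

\emph{The symbol of $g=g_{\beta_0}$ vanishes.} Write $\Theta=\Theta_0+g\eps_{i_0j_0}$. By (1), the $(i,j)$ entries of $\Theta_0$ with $x_i<x_j$ vanish, so the same holds for $\Psi(\Theta_0)$. Modulo $\fm$ the matrix $\Theta_0$ is diagonal, and $x_{i_0}\equiv x_{j_0}$. So the $(i_0,j_0)$ entry of $\Psi(\Theta)$ is $g$ times an element congruent to $\Psi'(x_{i_0})\equiv1$. All entries of $\Psi(\Theta)$ lie in the ideal $\Fil^pR$, hence so does $g$.

\emph{Conclusion.} Let $\pi$ be the symbol of $\varpi$, so that $t$ is a nonzero constant times a power of $\pi$. Let $\cM$ be the product over $\F[\pi]$ of the base changes of the $\cM_\tau$. The symbols of the $y$'s are the coordinates of $L$ in a standard chart of the product of Grassmannians. So $\Spec\gr R\to\cM\times\mathbb A^{n^2}$ is an immersion. By Proposition \ref{prop-model}, the target is integral of dimension $1+d+n^2$ where $\pi\neq0$, and has dimension at most $d+n^2$ where $\pi=0$. Lemma \ref{lem-Rees} applies.
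\end{proof}

\section{Changes of basis and computations}
Let $\beta=u^k\eps_{ij}\in\fk$ and $a\in\fm^l$ with $l\geq1$. The \emph{operation along $\beta$} replaces $e_j$ by $e_j+aE^ke_i$. Modulo $\fm^{l+1}$ it adds $a\deg\beta$ to $g_\beta$, and otherwise changes only the $g_{ijk'}$ with $k'>k$. So by successive approximation, operations along a finite set of nonresonant $\beta$ with $g_\beta\in\fm$ make all these $g_\beta$ vanish.

\subsection{No exceptional monomial}\label{subsec-none}
If there is no exceptional monomial, this gives a basis as in Proposition \ref{prop-criterion}. That covers Case G. In Case T, condition \eqref{eq-R} shows that an exceptional monomial has the form $\eps_{ij}$ with $x_i\equiv x_j$. So it also covers Case T when $0,r,s$ are distinct modulo $p$.

\subsection{One exceptional monomial}\label{subsec-one}
Suppose that exactly two of $0,r,s$ are congruent. By duality we may assume that they are divisible by $p$. After a rotation, $\lambda_1,\lambda_3\in\{0,p\}$ and $p\nmid\lambda_2$. Then $x_1\equiv x_2\not\equiv x_3$, and the unique exceptional monomial $\beta_0=\eps_{ij}$ has $\{i,j\}=\{1,2\}$. We find a basis as in Proposition \ref{prop-criterion}.

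\subsubsection{$\lambda_1=p$}
Here $|\lambda_1-\lambda_2|<p$, and $|x_1-x_2|<1$ by \eqref{eq-delta}. Let $\theta\in\fm$ be the coefficient of $E^0e_i$ in $E^{\lambda_{j-1}}\varphi(e_{j-1})\in N[\frac1E]$. Up to a nonzero constant, $\xi(\theta)$ is the coefficient of $\beta_0$ in $Y_\xi$.

The coefficient of $\beta_0$ in $\varphi(\beta_0)-\beta_0$ is $-1$. So modulo $\fm^{l+1}$ the operation along $\beta_0$ changes $\theta$ by a unit times $a$. It changes no $g_\beta$ of negative degree modulo $\fm^{l+1}$, since $\deg(u\beta_0)>0$. At each step of the approximation we first correct the nonresonant $g_\beta$ of negative degree, and then $\theta$. In the limit they all vanish, which gives (1) and (2).

\subsubsection{$\lambda_1=0$}
Here $\lambda_3=p$, and $\beta_0=\eps_{21}$ by \eqref{eq-delta}. The map $N/EN\to V/EV$ has rank $1$ at the closed point and at all points of characteristic $0$. So its $2\times2$ minors vanish, and we can choose $e_1,e_3\in EV$. Then $N\cap EV=\langle e_1,Ee_2,e_3\rangle$, also after any base change. This module is stable under $\partial$, so $g_{210}=g_{230}=0$.

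The monomials of negative degree in $\fk$ other than $\eps_{21}$ and $\eps_{23}$ are nonresonant, and operations along them keep $e_1,e_3$ in $EV$. This gives (1), with no exception. If $Y_\xi\in\fk$, then $(1+\epsilon Y_\xi)e_1$ lies in the lattice and is a multiple of $u^p\varphi(e_3)$. So it lies in $\langle e_1,ue_2,e_3\rangle$, which gives (2).

\subsection{The weights $\{0,p,2p\}$}\label{subsec-Steinberg}
\begin{prop}\label{prop-Steinberg}
In Case T with $\bv=\{0,p,2p\}$, the ring $R/\varpi$ is reduced.
\end{prop}
\begin{proof}
Irreducibility excludes $\lambda=(p,p,p)$, so we may assume $\lambda=(0,p,2p)$. Split off the unit entry of the matrix of $N\subset V$ by row and column operations. The remaining block is divisible by $E^p$ at all points of characteristic $0$, hence over $R$. Repeating this, we find $N=\langle f'_1,E^pf'_2,E^{2p}f'_3\rangle$ for a basis $f'$ of $V$ lifting $\varphi(\bar e)$.

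Let $I\subset R/\varpi$ be the ideal generated by the entries of $\Theta$. It is proper and independent of the basis. We work over $B=(R/\varpi)/I^2$ and write $v=u^p$. Since $\partial\bar e_j\in u^{p-1}N_0$, operations along all $u\eps_{ij}$ give $\partial e\equiv e\Theta$ modulo $u^2$. Constant changes of basis preserve this.

The congruence $\kappa_0\equiv1$ in Lemma \ref{lem-symbol} says that, in characteristic $p$,
\begin{equation}\label{eq-kappa}
\partial(u^{p-1})\equiv-u^{p-1}+v\pmod{uv}.
\end{equation}
Correcting $u^{p-1}$ by multiples of $u^{p+1},\dots,u^{2p-1}$, we find $\omega\in\F_p[u]$ and $c\in\F_p$ with $\partial\omega+u^{p-1}\equiv v+cv^2$ modulo $uv^2$. By \eqref{eq-Leibniz}, the basis $f=\varphi(e)(1+\omega\Theta)$ of $V$ satisfies
\[\partial f\equiv(v+cv^2)f\Theta\pmod{uv^2V}.\]
The lattice $N$ is freely generated by elements
\[b_1=f_1+Pf_2+Qf_3,\qquad b_2=v(f_2+P'f_3),\qquad b_3=v^2f_3,\]
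where $P,P',Q\in\fm B[u]$ have degrees less than $p$, $p$, $2p$. After a constant lower unipotent change of $e$, they have no constant term.

The operator $\partial$ is injective on $uB[u]/v$. So the condition $\partial b_1\in N$, read modulo $vV$, gives $P=0$ and $v\mid Q$. Likewise $\partial b_2\in N$ gives $P'=0$. Now $\partial b_1\in N$ says $v\Theta_{31}+\partial Q\equiv0$ modulo $v^2$. As $uv$ divides $\partial Q$, we get $\Theta_{31}=0$. By \eqref{eq-kappa}, $\partial(v+u^{p-1}v)\equiv v^2$ modulo $uv^2$, and $\partial$ is injective on $uvB[u]/v^2$. So $Q=y(v+u^{p-1}v)$ for some $y\in B$. Modulo $uN$ we obtain
\[\partial b_1\equiv\Theta_{21}b_2+y(1-\Theta_{11}+\Theta_{33})b_3,\qquad\partial b_2\equiv\Theta_{32}b_3,\qquad\partial b_3\equiv0.\]
Hence $IB=(y,\Theta_{21},\Theta_{32})$, and the coefficient of $b_3$ in $\partial b_1$ is $y$.

Modulo $I$ we have $b_j=v^{j-1}\varphi(e_j)$. A constant upper unipotent change of $e$ preserves our normalizations and the classes of the $b_j$ modulo $(I,u)N$. So we may assume that, modulo $(I,u)N$,
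\[e_1\equiv\eta_1(b_3+a_1b_1+a_2b_2),\qquad e_2\equiv\eta_2(b_1+a_3b_2),\qquad e_3\equiv\eta_3b_2,\]
with units $\eta_j$ and $a_j\in\fm$. Put $w=a_1y+a_2\Theta_{32}$ and $a'=a_2-a_1a_3$. Computing $\Theta$ from these formulas, and using $I^2B=0$, gives
\begin{gather*}
\eta_2\Theta_{21}=-\eta_1a_1w,\qquad\eta_3\Theta_{32}=\eta_2\bigl(\Theta_{21}-a'(y+a_3\Theta_{32})\bigr),\\
0=\eta_3\Theta_{31}=\eta_1(a_1\Theta_{21}-a'w).
\end{gather*}
The first two equations show $IB=(y)$, $\Theta_{32}\in\fm y$ and $\Theta_{21}\in\fm^2y$. The third then gives $a_1a_2y\in\fm^3y$. After lifting to $R/\varpi$ we have $I=(y)$ and
\begin{equation}\label{eq-relation}
y(a_1a_2+H+yH')=0\qquad\text{for some }H\in\fm^3\text{ and some }H'.
\end{equation}

Let $\xi$ be a tangent vector killing $a_1,a_2,a_3,y$. Then $Y_\xi$ lies in $\fk$ and is diagonal modulo $u$. Also $\xi$ kills all $g_{ij0}$ and $g_{ij1}$, which include the $g_\beta$ of negative degree. By Lemma \ref{lem-tangent}, $R$ is a quotient of $\cO[\![a_1,a_2,a_3,y,T_1,\dots,T_9]\!]$. It is reduced and equidimensional of dimension $13$, so it is defined by one equation. Modulo $\varpi$ this equation divides a series of the form \eqref{eq-relation}. That series is squarefree, because modulo $y$ its second factor has leading form $a_1a_2$.
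\end{proof}

\subsection{Two lifts in dimension $n\geq4$}\label{subsec-lifts}
Take $K=\Q_p$ and $n,p,\bv$ as in Theorem \ref{thm-counter}, so $h=p+5$. Let $J=\Z/n$ and $j^+=j+1$, and put
\[\lambda=(3,0,p+2,p+5,6,7,\dots,n+1),\qquad\lambda'=(2,p,p+3,5,6,7,\dots,n+1).\]
For $n=4$ only the first four entries are present. The shift \eqref{eq-shift} with $k_2=-1$, $k_4=1$ and all other $k_j=0$ turns $\lambda$ into $\lambda'$. The shift with $k_3=k_4=1$ turns $\lambda$ into $(3,1,3,5,6,\dots,n+1)$. This string of base $p$ digits has exact period $n$, so the $x_j$ are distinct modulo $\Z$. Hence the module \eqref{eq-monomial} is absolutely irreducible, already as a $\varphi$-module.

\begin{lemma}\label{lem-descent}
Let $\rho$ be crystalline of type $\bv$. Let $N'$ be a free $\fS$-module with an isomorphism $\varphi^*N'[\frac1E]\simeq N'[\frac1E]$, such that the $\varphi$-module $(N'/\varpi)[\frac1u]$ is irreducible. If $N'$ and $N(\rho)$ are isomorphic as $\varphi$-modules over $\cA$, they are so over $\fS$.
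\end{lemma}
\begin{proof}
Compare \cite[Prop.~2.1]{BLL}. The matrix $g$ of the isomorphism satisfies $g=A\varphi(g)A'^{-1}$ with $A,A'\in\GL_n(\fS[\frac1E])$. The zero of $E$ lies in the disc $|u|\leq|p|$, so this equation extends $g$ and $g^{-1}$ to the open unit disc. Base change of \'etale $\varphi$-modules from the bounded Robba ring to the Robba ring is fully faithful \cite[Thm.~6.3.3]{Ked}. So $g\in\GL_n(\fS[\frac1p])$. Scale $g$ to be integral and nonzero modulo $\varpi$. By irreducibility $\det g$ is nonzero modulo $\varpi$, hence a unit.
\end{proof}

\begin{prop}\label{prop-lifts}
There are crystalline $\rho,\rho'$ of type $\bv$, with the same absolutely irreducible reduction, whose Wach lattices reduce to the monomial lattices with exponents $\lambda$ and $\lambda'$.
\end{prop}
\begin{proof}
Let $(m_j)$ be an ordering of $\bv$, and let $a\in\cO$. Consider the filtered $\varphi$-module with basis $(d_l)$, where $d_{l+1}$ has filtration degree $-m_l$, and
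\begin{align*}
d_{i+1}&=p^{m_{i-1}}\varphi(d_i)+ap^{m_{j-1}}\varphi(d_j)&&\text{for }(i,j)=(2,1),(3,4),\\
d_{l+1}&=p^{m_{l-1}}\varphi(d_l)&&\text{for }l\neq2,3.
\end{align*}
The $d_l$ span a strongly divisible lattice. So this module is weakly admissible, and comes from a crystalline representation of type $\bv$.

Let $S=\cO[\![u,E^p/p]\!]\subset\cA$ and $\nu=\varphi(E)/p\in S^\times$. Put $y_l=\prod_{k\geq0}\varphi^k(\nu)^{m_{l-2-k}}\in S^\times$. By \eqref{eq-Berger}, the $e_l=y_lE^{m_{l-1}}d_l$ form a basis of the Wach module over $\cA$, and
\[e_{i+1}=E^{m_i}(\varphi(e_i)+af_i\varphi(e_j)),\qquad e_{l+1}=E^{m_l}\varphi(e_l),\qquad f_i=y_{i+1}/y_{j+1},\]
for the same indices. For $a=0$ and $m=\lambda$, Lemma \ref{lem-descent} gives $\rho$.

Now take $a^2=p$ and $m=(p+2,0,3,p+5,6,\dots,n+1)$. For both pairs, $m_j-m_i=p+2$ and $p\nmid m_{i-1}-m_{j-1}$. By \eqref{eq-basic}, $\nu=1-\eta E^{p-1}+\eta E^p/p$ with $\eta\in\fS^\times$, and $f_i\equiv\nu^{m_{i-1}-m_{j-1}}$ modulo $pS$. Hence
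\[f_i=w_0+w_1E^p/p+w_2(E^p/p)^2,\qquad w_0,w_1\in\fS^\times,\quad w_2\in S.\]
Multiply $e_2$ by $p^{-1}$ and $e_4$ by $p$, and write $e=\varphi(e)\cB$. The block of $\cB$ with rows $i,j$ and columns $i+1,j+1$ is $E^{m_i}$ times the first matrix below. The rest of $\cB$ is monomial. We use three column operations: subtract $aw_2E^{p-2}/p$ times the second column from the first; subtract $E^2/(aw_1)$ times the first from the second; add $aw_1^2E^{p-2}/(pw_0)$ times the second to the first. Their effect is
\[\begin{pmatrix}p&0\\af_i&E^{p+2}/p\end{pmatrix}\longmapsto\begin{pmatrix}p-w_1w_0^{-1}E^p&-aw_1^{-1}E^2\\aw_0&-w_0w_1^{-1}E^2\end{pmatrix}.\]
The new block is integral with determinant $E^{p+2}$. Up to units it reduces to $\diag(u^p,u^2)$.

A change of basis $g$ replaces $\cB$ by $\varphi(g)^{-1}\cB g$, and $\varphi$ sends the three multipliers into $\varpi pS$. So we reach a matrix $(1+C)\cB_1$ with $C\in\rM_n(\varpi pS)$ and $\cB_1,E^h\cB_1^{-1}\in\rM_n(\fS)$. The reduction of $\cB_1$ is monomial with exponents $\lambda'$.

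We remove $C$ as in \cite[\S3]{Liu}. Suppose the matrix is $(1+C)\cB_l$ with $C\in\rM_n(\varpi p^lS)$. Write $C=C_0+\varpi p^{-1}E^{p(l+1)}C_1$, with $C_0\in\varpi(p,E^p)^l\rM_n(\fS)$ and $C_1\in\rM_n(S)$, and put $\cB_{l+1}=(1+C_0)\cB_l$. Since $p(l+1)-h\geq l+2$, the matrix equals $\cB_{l+1}(1+H)$ with $H\in\varpi p^{-1}E^{l+2}\rM_n(S)$. The change of basis $(1+H)^{-1}$ turns it into $(1+\varphi(H))\cB_{l+1}$, and $\varphi(H)\in\rM_n(\varpi p^{l+1}S)$.

These changes of basis converge over $\cA$, and the $\cB_l$ converge to an element of $(1+\varpi\rM_n(\fS))\cB_1$. Lemma \ref{lem-descent} gives $\rho'$; a diagonal change of basis makes the units in its residual matrix constant. After an unramified twist of $\rho$, the two residual \'etale $\varphi$-modules are isomorphic. They are absolutely irreducible and $\Gamma$ is pro-$p$, so the actions of $\Gamma$ agree as well.
\end{proof}

\section{Components of the deformation rings}

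\begin{proof}[Proof of Theorems \ref{thm-three} and \ref{thm-generic}]
Assume $\Rv\neq0$. As $\Rv\subset R$, it suffices to show that $R$ is a domain. In Case T with $\bv=\{0,p,2p\}$, the ring $R[\frac1p]$ is regular and $R/\varpi$ is reduced by Proposition \ref{prop-Steinberg}. So the local ring $R$ is normal, hence a domain. In all other cases \S\S\ref{subsec-none}--\ref{subsec-one} provide the basis required by Proposition \ref{prop-criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-counter}]
Let $\bar\rho$ be the reduction in Proposition \ref{prop-lifts}, and let $\bar\cL$ be the reduced fiber of $\cL$ over the closed point of $\Spec\Rv$. It contains the two monomial lattices with exponents $\lambda$ and $\lambda'$. We show that the first one, $N_0$, is isolated. Then $\cL$ is disconnected, being proper over a complete local ring. It is $\cO$-flat, so $\cL[\frac1p]=\Spec\Rv[\frac1p]$ is disconnected too.

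By Lemma \ref{lem-L}, at every point of $\bar\cL$ the relative position of $\bar N\subset\varphi^*\bar N$ is bounded by $\bv$. At $N_0$ it equals $\bv$, so it is constant near $N_0$. Write a tangent vector of $\bar\cL$ at $N_0$ as $(1+\epsilon Z)N_0[\epsilon]$, where the set $\Sigma$ of monomials occurring in $Z$ is finite and disjoint from $\fk$. Stability under $\partial$ and constancy of the relative position give
\[\partial Z\in\fk,\qquad\varphi(Z)-Z\in\fk+\End(\varphi^*N_0).\]
The last module is spanned by monomials, and $\varphi(\beta)\in\End(\varphi^*N_0)$ only if $\beta\in\fk$. So, ignoring scalars,
\begin{equation}\label{eq-chain}
\text{if }\beta,\varphi(\beta)\notin\fk,\text{ then }\quad\beta\in\Sigma\iff\varphi(\beta)\in\Sigma.
\end{equation}

Suppose $\Sigma\neq\emptyset$. Since $h<2(p-1)$, the map $\varphi$ strictly lowers every exponent $k\leq-2$. By \eqref{eq-chain} and finiteness, all elements of $\Sigma$ have the form $u^{-1}\eps_{ij}$. As $\partial Z\in\fk$, they are resonant:
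\begin{equation}\label{eq-res}
\lambda_{i-1}-\lambda_{j-1}\equiv1\pmod p.
\end{equation}
Their degrees are nonzero. Take one whose degree has the largest absolute value. By \eqref{eq-chain} its image under $\varphi$ lies in $\fk$, so $\lambda_j-\lambda_i\geq p$. Thus $(i,j)$ is $(2,3)$, $(1,4)$ or $(2,4)$. The left side of \eqref{eq-res} is then congruent to $3$, $n-1$ or $1$ respectively. So $\Sigma$ contains $u^{-1}\eps_{24}$, which is $\varphi(u^{-1}\eps_{13})$ up to a scalar. By \eqref{eq-chain} it contains $u^{-1}\eps_{13}$. But $\lambda_n-\lambda_2\equiv n+1$, which contradicts \eqref{eq-res}. Hence $Z=0$, and $N_0$ is isolated.
\end{proof}

\begin{rmk}\label{rmk-sharp}
The familiar ordinary components show that \eqref{eq-generic} is sharp. Let $K=\Q_p$ and $\bv=\{0,h\}$, where $h=a(p-1)$ and $1\leq a\leq\frac{p-1}2$. Then \eqref{eq-generic} holds for all $|k|<\frac h{p-1}$. Let $\chi$ be the cyclotomic character, and let $\psi_1,\psi_2$ be unramified characters with distinct reductions. The representations $\psi_1\oplus\psi_2\chi^h$ and $\psi_1\chi^h\oplus\psi_2$ lift the same semisimple $\bar\rho$. The trace of $\bar N/u\to\varphi^*\bar N/u=\bar N/u$ is a regular function on the projective scheme $\bar\cL$, and it takes different values at the reductions of these two lifts. So $\Spec\Rv[\frac1p]$ is disconnected.
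\end{rmk}

\end{document}
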